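# The diameter of Morgenstern's Ramanujan graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a sufficiently large odd prime power. We prove that Morgenstern's $(q+1)$-regular Ramanujan graphs $X$ of prime-power level have diameter $\frac43\log_q|X|+O_q(1)$. This proves a conjecture of Sardari and Zargar for all large odd $q$. The previous unconditional upper bound was the spectral bound $2\log_q|X|+O(1)$ of 1988. The result follows from optimal strong approximation for a definite quadratic form in four variables.

## 1. Introduction

Let $q$ be an odd prime power, $A=\mathbb F_q[t]$, $F=\mathbb F_q(t)$ and $s=t-1$. Write $|f|=q^{\deg f}$. Fix a nonsquare $\nu\in\mathbb F_q$. Let $\mathbb B$ be the quaternion algebra over $F$ with
$$\mathbf i^2=\nu,\qquad \mathbf j^2=s,\qquad \mathbf{ij}=-\mathbf{ji},$$
and let $\mathfrak O=A\langle1,\mathbf i,\mathbf j,\mathbf{ij}\rangle$. We write $\bar x$ for the conjugate and $\operatorname{tr}$ for the reduced trace. The reduced norm is
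$$N(x)=x_1^2-\nu x_2^2-(t-1)(x_3^2-\nu x_4^2).$$

There are $q+1$ elements $1+\alpha\mathbf j$ of norm $t$ with $\alpha\in\mathbb F_q[\mathbf i]$. For monic $g$ coprime to $ts$, they generate a subgroup of $(\mathfrak O/g)^\times/(A/g)^\times\cong\mathrm{PGL}_2(A/g)$. Its Cayley graph is Morgenstern's Ramanujan graph $X^{q,g}$ [Mo].

### Previous results

Lubotzky, Phillips and Sarnak [LPS] showed that a $(q+1)$-regular Ramanujan graph $X$ has diameter at most $2\log_q|X|+O(1)$. The typical distance is $(1+o(1))\log_q|X|$ [LP, Sa]. Sardari [Sa] found LPS graphs of diameter at least $\frac43\log_q|X|+O(1)$.

Sardari and Zargar [SZ1] proved the same lower bound for infinitely many Morgenstern graphs with $q\equiv3\pmod4$. They conjectured that
$$\operatorname{diam}X^{q,g}\le(\tfrac43+\varepsilon)\log_q|X^{q,g}|+O_\varepsilon(1),$$
at least for odd $q$ and irreducible $g$. They derived this from an unproved twisted Linnik–Selberg conjecture.

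The underlying problem is to solve $N(x)=f$ with $x$ prescribed modulo $g$. The conjectured range is $\deg f\ge(4+\varepsilon)\deg g+O_\varepsilon(1)$. It is known for forms in at least five variables, while in four variables the known exponent is $6+\varepsilon$ [SZ2]. That exponent recovers only the constant $2$. To my knowledge, no smaller constant was known unconditionally for the LPS or Morgenstern graphs.

### Results

Below, $q_0$ is an absolute constant and $n_0(q)$ depends only on $q$.

**Theorem A.** *Let $q\ge q_0$ be odd, and let $g$ be coprime to $t(t-1)$, of degree $n\ge n_0(q)$. Then $\operatorname{diam}X^{q,g}\le4n+4$. If $g$ is a power of an irreducible polynomial, then*
$$4n\le\operatorname{diam}X^{q,g}\le4n+4,$$
*so the diameter is $\frac43\log_q|X^{q,g}|+O(1)$.*

**Theorem B.** *Let $q\ge q_0$ be odd, $\deg g=n\ge n_0(q)$ and $g(1)\ne0$. Let $f$ be coprime to $(t-1)g$, with $\deg f\ge4n+3$. Then every $\lambda\in\mathfrak O/g$ with $N(\lambda)\equiv f$ lifts to some $x\in\mathfrak O$ with $N(x)=f$. If $f(1)=1$, one can take $x\equiv1\pmod{\mathbf j}$.*

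Multiplying by a unit of $\mathfrak O$ reduces Theorem B to $f(1)=1$. From now on, $g$ is monic of degree $n\ge1$ with $g(1)\neq0$, and $f$ is coprime to $g$, of degree $k\ge4n$, with $f(1)=1$. Put
$$R(\lambda)=\#\{x\in\mathfrak O:N(x)=f,\ x\equiv1\ (\mathbf j),\ x\equiv\lambda\ (g)\},$$
$$\bar R=\frac{\sum_{f'\mid f,\ f'\text{ monic}}|f'|}{|\mathrm{SL}_2(A/g)|}\ \ge\ q^{k-3n}.$$

**Theorem C.** *For every odd $q$ and every $\lambda$ with $N(\lambda)\equiv f \pmod g$,*
$$|R(\lambda)-\bar R|\le15\cdot4^{3k-7n}\,q^{3k/4-2n+7}.$$

For $q>2^{24}$, Theorem C alone gives diameter at most $\bigl(4+\frac{40}{\log_2q-24}\bigr)n+O_q(1)$. This beats the spectral bound once $q>2^{44}$. I have not computed $q_0$. The conjecture remains open for small or even $q$, as does its analogue for LPS graphs.

### Method

We use a mechanism that also appears in Kharlampovich, Pak and Vdovina [KPV] and has its roots in [LPS, Mo]. Class number one and control of the units identify the vertices at every level with explicit residues. A fixed Hecke operator acts on these residues, and Jacquet–Langlands and Ramanujan–Petersson bound it.

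In [KPV] this is applied along a tower of levels. Over $\mathbb F_q[t]$ the residues are the points of a variety, and we apply it along all constant field extensions of odd degree. This bounds $R-\bar R$ in mean square (§2).

We then show that the dominant part of $R$ is the trace function of a local system, which makes the bound pointwise (§§3–5). The use of vanishing cycles follows Katz [K1] and Sawin [Sw]. Our varieties are singular in codimension one at infinity, so we replace smoothness by a local product structure, in the spirit of [Dr2].

Two kinds of residues need more. For those near a constant torus, Frobenius exchanges the two large exceptional loci, so their trace vanishes (§5). For those proportional to a small quaternion, we use Waldspurger's formula (§6).

Implied constants are absolute unless indicated, and $x_+=\max(x,0)$.

## 2. The mean square

For an $\mathbb F_q$-algebra $\mathcal R$, put $\mathfrak O_{\mathcal R}=\mathfrak O\otimes\mathcal R$. Define the *size* of an element by
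$$\operatorname{sz}(\alpha+\beta\mathbf j)=\max(2\deg\alpha,\ 2\deg\beta+1),\qquad\alpha,\beta\in\mathcal R[\mathbf i][t].$$
On $\mathfrak O$ itself, $\operatorname{sz}(x)=\deg N(x)$.

The algebra $\mathbb B$ is ramified exactly at $s$ and $\infty$. Its maximal order $\mathfrak O$ is a skew polynomial ring in $\mathbf j$ over $\mathbb F_{q^2}$. Hence $\mathfrak O$ has class number one, and $\mathfrak O^\times\to(\mathfrak O/\mathbf j)^\times$ is bijective.

Let $S$ be the $\mathbb F_q$-variety of residues $\lambda$ modulo $g$ with $N(\lambda)\equiv f$. It is a torsor under the Weil restriction of $\mathrm{SL}_2$ from $A/g$. So it is smooth and geometrically connected of dimension $3n$, and $|S(\mathbb F_q)|\ge2^{-n}q^{3n}$. Let $\pi:\mathcal V\to S$ be reduction modulo $g$, where
$$\mathcal V=\{x:\operatorname{sz}(x)\le k,\ N(x)=f,\ x\equiv1\ (\mathbf j)\}.$$
Its fibres $V_\lambda$ satisfy $R(\lambda)=|V_\lambda(\mathbb F_q)|$.

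For odd $m$, the element $\nu$ is still a nonsquare in $\mathbb F_{q^m}$. Write $R_m,\bar R_m$ for the corresponding quantities over that field.

**Lemma 1.** *For odd $m$, we have $\sum_{\lambda\in S(\mathbb F_{q^m})}|R_m(\lambda)-\bar R_m|^2\le4^kq^{mk}$.*

*Proof.* We may take $m=1$. Let $\mathsf U\subset\widehat{\mathfrak O}^\times$ be the principal congruence subgroup of level $g\mathbf j$. The two properties of $\mathfrak O$ above give
$$\mathbb B^\times\backslash\widehat{\mathbb B}^\times/\mathsf U=(\mathfrak O/g)^\times.$$
Each of the $\sum_{f'\mid f}|f'|$ right ideals of norm $(f)$ has a unique generator $x\equiv1\pmod{\mathbf j}$, and $N(x)=f$. As in [KPV, §4], the Hecke operator is therefore $T_f\varphi(\lambda)=\sum_x\varphi(x^{-1}\lambda)$. Thus $R=T_f\delta_1$.

The one-dimensional automorphic representations contribute only functions of $N(\lambda)$. The projection of $R$ to the functions of $N(\lambda)$ is $\bar R\,1_S$. On their orthogonal complement, Jacquet–Langlands and Drinfeld's Ramanujan–Petersson theorem [Dr1] bound $\|T_f\|$ by $|f|^{1/2}$ times the number of monic divisors of $f$. This is at most $2^kq^{k/2}$. ∎

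## 3. Geometry at infinity

Put
$$k'=k-2n-1,\qquad r=\lceil k'/2\rceil=\lfloor k/2\rfloor-n\ge n,\qquad d=2r-n+3.$$

### A compactification

Extend $\mathfrak O$ to the bundle
$$\mathcal L_m=\mathcal O(\lfloor m/2\rfloor)^2\oplus\mathcal O(\lfloor(m-1)/2\rfloor)^2$$
on $\mathbb P^1$ whose global sections are the elements of size at most $m$. The first summand is spanned by $1,\mathbf i$.

Let $\lambda\in S(\mathcal R)$, where $\mathcal R$ is a field or a discrete valuation ring. Put
$$\mu=\mathbf j\bar\lambda,\qquad\Lambda=\{y\in\mathcal L_{k'}:\operatorname{tr}(y\mu)\equiv0\ (g)\}.$$
Choose a lift $\tilde\lambda\in\mathfrak O_{\mathcal R}$ with $N(\tilde\lambda)\equiv f\ (g^2)$ and $\tilde\lambda\equiv1\ (\mathbf j)$. Let $\mathcal E\subset\mathcal L_k\oplus\mathcal O$ be the sheaf of pairs $(x,w)$ with
$$x\equiv w\ (\mathbf j),\qquad x\equiv w\tilde\lambda\ (g),\qquad\operatorname{tr}(x\bar{\tilde\lambda})\equiv2fw\ (g^2).$$
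On $\mathbb A^1$ these are the pairs $(w\tilde\lambda+gy\mathbf j,w)$ with $y\in\Lambda$. There is an exact sequence $0\to\Lambda\to\mathcal E\xrightarrow{w}\mathcal O\to0$. The quadratic form
$$Q(x,w)=\frac{fw^2-N(x)}{g^2s}$$
maps $\mathcal E$ to $\mathcal O(k')$ and restricts to $N(y)$ on $\Lambda$. Write $\langle\,,\rangle$ for its bilinear form.

Since $\Lambda\supset\mathcal L_{k'}(-n)$ and $k\ge4n$, we have $H^1(\Lambda)=0$ on every fibre. So $H^0(\mathcal E)$ is free of rank $2k'+3-n$ and commutes with base change.

Let $Z\subset H^0(\mathcal E)$ be the cone $Q=0$, and let $\bar V=\mathbb PZ$. For $x\in V_\lambda$, expanding $N(x-\tilde\lambda)\equiv0\ (g^2)$ shows that $(x,1)\in H^0(\mathcal E)$. Hence $V_\lambda=\bar V\cap\{w\ne0\}$. The cone over $\bar V\cap\{w=0\}$ is
$$C=\{y\in H^0(\Lambda):N(y)=0\}.$$

A variety in $\mathbb A^M$ cut out by $M'$ equations of degree at most two has total compactly supported Betti number at most $3\cdot4^{M+M'}$ [K2, Theorem 12]. Thus
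$$\sum_i\dim H^i_c(V_\lambda)\le B:=3\cdot4^{3k-7n}.\tag{1}$$
Cohomology is geometric and $\ell$-adic, with $\ell\nmid q$.

### Obstructed points

Let $\mathcal R=\kappa$ be algebraically closed. Identify $\mathfrak O_\kappa$ with the matrices over $\kappa[t]$ whose lower left entry is divisible by $s$. Then $N=\det$, conjugation is the adjugate, and
$$M_2(\mathcal O(r))(-[1]-[\infty])\subset\mathcal L_{k'}\subset M_2(\mathcal O(r)).\tag{2}$$

For column vectors, write $v\wedge u=\det(v,u)$, and let $v^\flat$ be the row vector $v\wedge(\cdot)$. The degree of a vector or matrix is the largest degree of an entry. It is *primitive* if its entries are coprime.

Each nonzero $y\in C$ factors, uniquely up to constants, as
$$y=\phi\,uv^\flat.$$
Here $u,v$ are primitive of degrees $a,b$, and $\deg\phi\le e:=r-a-b$. With $g_0=\gcd(\phi,g)$, we have
$$v\wedge\mu u\equiv0\pmod{g/g_0}.\tag{3}$$
That is, the fractional-linear map $\mu$ takes $[u]$ to $[v]$ modulo $g/g_0$.

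Call $y$ *obstructed* if there are nonzero $\xi,\zeta\in\kappa[t]^2$ and some $c\in\kappa[t]$ with
$$\begin{gathered}\deg\xi\le n+2-a,\qquad\deg\zeta\le n+2-b,\\ \xi\equiv c\bar\mu v,\quad\zeta\equiv c\mu u\pmod g,\qquad\xi\wedge u=v\wedge\zeta.\end{gathered}\tag{4}$$

Write the image of $\langle y,\cdot\rangle:\Lambda\to\mathcal O(k')$ as $\mathcal O(k')(-\Delta)$, with $\Delta$ effective. Put $\mathcal T=(\Lambda\cap y^\perp)(-\Delta)$.

**Lemma 2.** *If $y$ is not obstructed, then $H^1(\mathbb P^1,\mathcal T)=0$.*

*Proof.* Suppose $H^1(\mathcal T)\ne0$. By Serre duality there is a nonzero map $\psi:\mathcal T\to\mathcal O(-2)$.

We first show that $\psi$ is nonzero on each of the two totally isotropic planes $W=\{uv'^\flat\}$ and $W=\{u'v^\flat\}$ through $y$. Since $u,v$ are primitive, $\operatorname{tr}(\,\cdot\,\mu)$ maps $\mathcal L_{k'}\cap W$ onto $\kappa[t]/g$. So the line bundle $\mathcal T/(\mathcal T\cap W)$ has degree
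$$\deg\Lambda-k'-\deg(\Lambda\cap W)=k'-2-\deg(\mathcal L_{k'}\cap W).$$
Every rank two subbundle of $\mathcal L_{k'}$ has degree at most $k'-1$, except the span of $1,\mathbf i$ when $k'$ is even. That span is not totally isotropic. So the quotient has degree at least $-1$, and $\psi$ cannot factor through it.

Next, regard $\phi$ as a section of $\mathcal O(e)$. We claim that $\Delta\le\operatorname{div}\phi+[1]+[\infty]$. Away from the zeros of $g$, this follows from (2). At a zero of $g$, the matrix $uv^\flat\mu$ has rank one. It is therefore not scalar, and it pairs nontrivially with some traceless matrix. This proves the claim.

Let $\mathcal K\subset\mathcal O(a-4)^2\oplus\mathcal O(b-4)^2$ consist of the pairs $(u',v')$ with $v\wedge\mu u'+v'\wedge\mu u\equiv0\ (g)$. By (2) and the claim,
$$(u',v')\mapsto s^2\phi\,(u'v^\flat+uv'^\flat)$$
maps $\mathcal K$ into $\mathcal T$. Its composite with $\psi$ has the form $(\xi\wedge u'+v'\wedge\zeta)/g$, with polynomial vectors $\xi,\zeta$. Both are nonzero by the first step.

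Regularity at infinity gives the degree bounds in (4). Regularity at $g$ says that the numerator is, modulo $g$, a multiple of the form defining $\mathcal K$. This gives the congruences. The last identity holds because $(u,-v)$ maps to zero. ∎

### Vanishing cycles

Let $T=\operatorname{Spec}\mathcal R$, where $\mathcal R$ is a henselian discrete valuation ring containing its algebraically closed residue field $\kappa$. Let $\lambda\in S(\mathcal R)$. A subscript $0$ denotes the special fibre. Extend the constant sheaf $\mathbb Z/\ell^m$ by zero from $V_\lambda$ to $\bar V$, and let $R\Phi$ be its complex of vanishing cycles.

**Lemma 3.** *If $y\in C_0\setminus\{0\}$ is not obstructed, then $R\Phi$ vanishes near $[y]$.*

*Proof.* We show that near $y$ the pair $(Z,w)$ is, étale locally, smooth over a constant family.

*Step 1: $(\mathcal E,Q,w)$ is constant locally on $\mathbb P^1$.* Away from $g$ it does not depend on $\lambda$. The element $\tilde\lambda_0\tilde\lambda^{-1}\in\mathrm{SL}_2(\mathcal R[t]/g^2)$ is a product of elementary matrices. So it lifts to $\beta\in\mathrm{SL}_2(\mathcal R[t])$, which we may take to be $1$ on the special fibre. Away from $1$ and $\infty$, the map $(x,w)\mapsto(\beta x,w)$ identifies $\mathcal E$ with $\mathcal E_0\otimes_\kappa\mathcal R$, preserving $Q$ and $w$.

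*Step 2: the model.* Write $\Delta=\sum e_p[p]$. Each stalk of $\Lambda_0$ is spanned by isotropic vectors. Away from $g$, use multiples of matrix units. At $g$, right multiplication by a lift of $\mu$ identifies the stalk with the matrices of trace divisible by $g$. These are spanned by
$$e_{12},\quad e_{21},\quad ge_{11},\quad\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.$$
So for each $p\in\Delta$ there are a neighbourhood $U_p$, on which Step 1 applies, and a nowhere vanishing isotropic section $\iota_p$ of $\Lambda_0$ on $U_p$ with $\operatorname{ord}_p\langle y,\iota_p\rangle=e_p$.

Let $\mathcal M$ be the $\kappa$-scheme of tuples $(w,(D_p,\bar z_p)_p)$ of the following kind. The entry $w$ is a scalar, the $D_p\subset U_p$ are disjoint effective divisors of degrees $e_p$, and $\bar z_p$ is a section of $\mathcal E_0/\mathcal O\iota_p$ over $D_p$ satisfying
$$w(\bar z_p)=w,\qquad\langle\bar z_p,\iota_p\rangle=0,\qquad Q(\bar z_p)=0.$$
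The second equation makes the third well defined.

Let $\tilde Z$ parametrize $z\in Z$ together with such divisors $D_p$ on which $\langle z,\iota_p\rangle$ vanishes. By Weierstrass preparation, $\tilde Z\to Z$ is étale at $\tilde y=(y,(e_p[p])_p)$. Restriction to the divisors gives a map $\tilde Z\to\mathcal M\times_\kappa T$.

*Step 3: this map is smooth at $\tilde y$.* Consider a small extension of Artin local rings with kernel $\kappa\epsilon$. Suppose we are given a deformation $(z,(D_p))$ of $\tilde y$ over the quotient, and a lift $(w',(D_p',\bar z_p'))$ of its image. We must lift $z$ compatibly.

Near $p\in\Delta$, take any local lift $z'$ with the prescribed $w'$ and $\bar z'_p$. Then $\langle z',\iota_p\rangle$ is a local equation for $D'_p$, and $Q(z')$ vanishes on $D_p'$. So $c=Q(z')/\langle z',\iota_p\rangle$ is regular, and it is zero modulo $\epsilon$. The section $z'-c\iota_p$ is a compatible lift with $Q=0$. Away from $\Delta$, local lifts exist because $\langle y,\cdot\rangle$ is surjective on $\Lambda_0$.

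Two local lifts differ by $\epsilon z''$, where $z''\in\Lambda_0\cap y^\perp$ and, near $p$, also $z''\in\Lambda_0(-\Delta)+\mathcal O\iota_p$. Near $p$ we have $\Lambda_0=\mathcal O\iota_p\oplus(\Lambda_0\cap y^\perp)$. So the local lifts form a torsor under $\mathcal T$. By Lemma 2 a global lift exists.

Our sheaf, pulled back to $\tilde Z$, comes from the extension by zero from $\{w\ne0\}\subset\mathcal M$. A constant family has no vanishing cycles [De1, 2.16], and vanishing cycles commute with smooth pullback. The lemma follows. ∎

We also use two standard facts [SGA7, XIII; Il, §4]. Since $\bar V$ is proper, there is an exact sequence
$$\cdots\to H^i_c(V_0)\to H^i_c(V_{\bar\eta})\to H^i(\bar V_0,R\Phi)\to H_c^{i+1}(V_0)\to\cdots,\tag{5}$$
where $\bar\eta$ is the geometric generic point of $T$. Proposition 4 below shows that both fibres of $\bar V$ have dimension at most $d$. Hence $R\Phi[d]$ is semiperverse, and for closed $\Sigma'\subset\bar V_0$,
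$$H^i(\Sigma',R\Phi)=0\qquad\text{for }i>d+\dim\Sigma'.\tag{6}$$
These statements pass to $\ell$-adic coefficients.

## 4. The obstructed set

Fix $\lambda\in S(\kappa)$, with $\kappa$ algebraically closed. For $g'\mid g$, let $\Gamma(g';a,b)$ be the scheme of pairs $([u],[v])$, primitive of degrees $a,b$, with $v\wedge\mu u\equiv0\ (g')$. On it, $\mu u\equiv\rho v\ (g')$ for a unit $\rho$, which we call the *multiplier*.

Fix a point $([u],[v])$. Any other solution $v'$ of degree at most $b$ has $g'\mid v\wedge v'$, and $v\wedge v'=0$ only if $v'\in\kappa v$. So the fibre over $[u]$ has dimension at most $(2b-\deg g'+1)_+$. Exchanging the roles of $u$ and $v$ gives
$$\dim\Gamma(g';a,b)\le2b+1+(2a-\deg g'+1)_+.\tag{7}$$

**Proposition 4.** *We have $\dim C\le d$. The obstructed set has dimension at most $r+8$.*

*Proof.* Stratify by $(a,b,g_0)$, and put $e_0=\deg g_0$. Conditions (3) and (4) are symmetric under $(u,v,\mu,\xi,\zeta)\leftrightarrow(v,u,\bar\mu,\zeta,\xi)$, so assume $a\le b$.

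The fibre of a stratum over $[u]\in\mathbb P^{2a+1}$ has dimension at most
$$e-e_0+1+(2b-n+e_0+1)_+=\max(e-e_0+1,\ e+2b-n+2).\tag{8}$$
Hence the stratum has dimension at most
$$\max(r+2-e_0,\ 2r-n+3-e)\le d.\tag{9}$$

Now let $y$ be obstructed. Let $v_1\ne0$ have least degree $m$ subject to $v_1\wedge\mu u\equiv0\ (g)$. Both $g_0v$ and $\zeta$ satisfy this congruence. So $m\le b+e_0$ and $m\le n+2-b$, and (8) is at most $r-a-m+4$.

By minimality, the content $g_1$ of $v_1$ divides $g$. Subdivide the obstructed set further by $(m,g_1)$. Let $\Omega$ be one of the resulting pieces, and let $Y\subset\mathbb P^{2a+1}$ be its image. Then
$$\dim\Omega\le\dim Y+r-a-m+4.\tag{10}$$
Applying (7) to $\Gamma(g/g_1;a,m-\deg g_1)$ gives
$$\dim Y\le\min\bigl(2a+1,\ 2m+1-\deg g_1+(2a-n+1)_+\bigr).\tag{11}$$
Since $a+m\le n+2$, this is at most $a+m+4$. Now use (10). ∎

For $k$ close to $4n$ we need to save a multiple of $n$. Define the *height* $\operatorname{ht}(\lambda)$ as the least size of a nonzero element of $\kappa[t]\lambda+g\mathfrak O_\kappa$. It is given by linear conditions, so it does not change under extension of the ground field.

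**Proposition 5.** *There are absolute constants $10\le K_0\le K$ with the following property. Let $\delta\ge1$, $r\le n+\delta$ and $\operatorname{ht}(\lambda)>K\delta$. Let $P_\lambda$ be the $\kappa(t)$-span of*
$$\{y_0\in\mathfrak O_\kappa:\operatorname{sz}(y_0)\le K_0\delta,\ \operatorname{tr}(y_0\mu)\equiv0\ (g)\}.$$
*Then $\dim P_\lambda\le2$. Outside a set of dimension at most $r-\delta$, every obstructed $y$ is orthogonal to a nonzero isotropic vector of $P_\lambda$.*

*Proof.* Suppose the displayed set contains three independent vectors. They give three independent linear forms, with coefficients of degree $O(K_0\delta)$, that kill $\lambda$ modulo $g$. By Cramer's rule, the nonzero vector of their $3\times3$ minors is a multiple of $\lambda$ modulo $g$. So $\operatorname{ht}(\lambda)=O(K_0\delta)$, which is excluded if $K$ is large.

Now let $\Omega$ be a piece as above with $\dim\Omega>r-\delta$. We have $e\ge e_0$ and $2a\le n+\delta$. So (9)–(11) give
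$$e_0,\ \deg g_1=O(\delta),\qquad m=a+O(\delta),\qquad\dim Y\ge2a-O(\delta).$$
If $a\le C_2\delta$ for an absolute constant $C_2$, then $s\,uv_1^\flat$ is isotropic and orthogonal to $y$. It lies in $P_\lambda$ if $K_0$ is large. It remains to show that $a>C_2\delta$, with $C_2$ large, forces $\operatorname{ht}(\lambda)=O(\delta)$. In that case $n\ge 2a-\delta$ is also large compared with $\delta$.

We use reduced bases. A submodule of $\kappa[t]^p$ of colength $c$ has a basis whose degrees $h_1\le\dots\le h_p$ are its successive minima and sum to $c$. Its elements of degree at most $L$ form a space of dimension
$$\sum_i(L+1-h_i)_+.\tag{12}$$

*Step 1: few multipliers.* We find $g'\mid g$ of degree $n-O(\delta)$, integers $a',b'=a+O(\delta)$, and a constructible set $Y'\subset\Gamma(g';a',b')$ of dimension at least $2a-O(\delta)$. At each point of $Y'$ the multiplier will satisfy
$$\alpha\det\mu\equiv\beta\rho^2\pmod{g'}\tag{13}$$
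for some $(\alpha,\beta)\ne0$ of degree $O(\delta)$. Fix a large absolute constant $C_1$, chosen before $C_2$.

*Case 1: $2a\le n-C_1\delta$.* Take $g'=g/g_1$, $a'=a$ and $b'=m-\deg g_1$. Let $Y'$ be a component of $\Gamma(g';a',b')$ of largest dimension.

A tangent vector $(\dot u,\dot v)$ is determined by $(\alpha,\beta)=(u\wedge\dot u,v\wedge\dot v)$, which has degree at most $2a+O(\delta)$. Differentiate $v\wedge\mu u\equiv0$ and use $\mu u\wedge\mu\dot u=\det\mu\cdot u\wedge\dot u$. This gives (13). The identity just used is the infinitesimal form of the difference formula behind the isometry lemma of [KPV].

So the module of solutions of (13), which has colength $\deg g'$, contains a space of dimension at least $2a-O(\delta)$ in degrees at most $2a+O(\delta)$. If both terms of (12) were positive, the dimension would be at most $4a-n+O(\delta)$. This is too small when $C_1$ is large. Hence $h_1=O(\delta)$.

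*Case 2: $2a>n-C_1\delta$.* Let $\Theta$ be the linear space of pairs of matrices $(\theta_1,\theta_2)$ of degree at most $n+2$ with
$$\mu\theta_1\equiv\theta_2\mu\ (g),\qquad\operatorname{tr}\theta_1=\operatorname{tr}\theta_2\equiv0\ (g/g_0).$$
The traceless pairs of degree less than $n$ form a subspace $\Theta_0$ of codimension $J\le e_0+27=O(\delta)$.

Let $\mathcal J\subset\mathbb P^{2a+1}\times\mathbb P\Theta$ be the closed set $u^\flat\theta_1=0$, $\det\theta_2=0$. By (4), it contains a point $(\theta_1,\theta_2)=(u\xi^\flat,\zeta v^\flat)$ above each $[u]\in Y$, and this $\theta_1$ determines $[u]$.

A general linear subspace $P\subset\mathbb P^{2a+1}$ of codimension $\dim Y-J$ meets $Y$ in dimension $J$. The image of $\mathcal J|_P$ in $\mathbb P\Theta$ is then closed of dimension at least $J$, so it meets $\mathbb P\Theta_0$. Therefore the projection $Y_0\subset\mathbb P^{2a+1}$ of the part of $\mathcal J$ over $\mathbb P\Theta_0$ meets every general such $P$. It follows that $\dim Y_0\ge\dim Y-J\ge2a-O(\delta)$.

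Over $\mathbb P\Theta_0$ both matrices are nilpotent. Both are nonzero, since they have degree less than $n$ and are conjugate modulo $g$. So
$$\theta_1=\beta\,u'u'^\flat,\qquad\theta_2=\alpha\,v'v'^\flat,$$
where $u',v'$ are primitive of degrees $a',b'$, and $u$ is a polynomial multiple of $u'$. Pass to a part of $Y_0$ of the same dimension on which $a'$, $b'$ and $\gcd(\beta,g)$ can be taken constant.

This part has dimension at most $(a-a')+(2a'+1)$. Hence $a'=a-O(\delta)$, the points $[u']$ fill a set of dimension at least $2a-O(\delta)$, and $\deg\beta<n-2a'=O(\delta)$.

The conjugacy relation reads
$$\beta\,(\mu u')(\mu u')^\flat\equiv\alpha\det\mu\;v'v'^\flat\pmod g.$$
Thus $\gcd(\alpha,g)=\gcd(\beta,g)$. Modulo $g'=g/\gcd(\beta,g)$ we obtain $\mu u'\equiv\rho v'$ and (13). Finally, (7) gives $b'\ge a-O(\delta)$, while $\deg\alpha+2b'<n$. So $b'=a+O(\delta)$ and $\deg\alpha=O(\delta)$. Let $Y'$ be the set of these pairs $([u'],[v'])$.

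*Step 2: small height.* The pairs $(\alpha,\beta)$ vary in dimension $O(\delta)$. Fix one for which the corresponding vectors $(u,v)$ still fill a set of dimension at least $2a-O(\delta)$. Then $\beta\ne0$, and $\rho^2$ is determined modulo $g''=g'/\gcd(\beta,g')$. Put $n''=\deg g''=n-O(\delta)$.

A unit modulo $g''$ has finitely many square roots. So for some $\rho$ the module
$$\{(u,v)\in\kappa[t]^4:\mu u\equiv\rho v\ (g'')\}$$
contains a space of dimension at least $2a-O(\delta)$ in degrees at most $a+O(\delta)$. Its minima are at most $n''$ and sum to $2n''$. With one, three or four positive terms, (12) would be at most $a+O(\delta)$, $3a-n+O(\delta)$ or $4a-2n+O(\delta)$ respectively. Each is too small. So exactly two terms are positive, and $h_1+h_2=O(\delta)$.

The first two basis vectors give $2\times2$ matrices $U,V$ of degree $O(\delta)$ with $\mu U\equiv\rho V\ (g'')$. If $Uz=0$ for a nonzero $z$ of degree $O(\delta)$, then $Vz\equiv0$, so $Vz=0$. This contradicts independence. Thus $\det U\ne0$, and likewise $\det V\ne0$.

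Hence $\gamma'=(g/g'')V\bar U$ is nonzero, has degree $O(\delta)$, and is a multiple of $\mu$ modulo $g$. The element $s\bar\gamma'\mathbf j\in\mathfrak O_\kappa$ shows that $\operatorname{ht}(\lambda)=O(\delta)$. ∎

## 5. From the mean square to every residue

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. We use Deligne's theory of weights [De2].

**Lemma 6.** *Let $U/\mathbb F_q$ be smooth and geometrically connected. Let $\mathcal D=\sum n_j\mathcal F_j$, where the $\mathcal F_j$ are distinct irreducible pure lisse sheaves and the $n_j$ are nonzero integers. Suppose the trace function of $\mathcal D$ has mean square $O_{\mathcal D}(q^{mI})$ on $U(\mathbb F_{q^m})$ as $m\to\infty$. Then every $\mathcal F_j$ has weight at most $I$.*

*Proof.* Suppose the largest weight is $\omega>I$, and let $\mathcal D'$ be the part of weight $\omega$. The mean square of its trace, divided by $q^{m\omega}$, tends to zero.

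By the trace formula, this quotient equals, up to $o(1)$, the trace of $\mathrm{Frob}^m$ on the geometric coinvariants of $\mathcal D'\otimes\mathcal D'^\vee$. All eigenvalues there have modulus one. The sheaves $\mathcal F_i\otimes\mathcal F_j^\vee$ are semisimple. So by Schur's lemma the eigenvalue $1$ has multiplicity $\sum n_j^2>0$, summed over the constituents of $\mathcal D'$. The Cesàro mean in $m$ is therefore positive, a contradiction. ∎

Consider an open set $S^\circ\subset S$ and an integer $\sigma\ge0$ satisfying the following.

> **(H)** The complement of $S^\circ$ has codimension at least two and contains at most half of $S(\mathbb F_q)$. At every geometric point of $S^\circ$, the obstructed set has dimension at most $\sigma$.

Put $I=d+\sigma+2$.

**Proposition 7.** *Assume (H). For $i\ge I$, the sheaf $R^i\pi_!\overline{\mathbb Q}_\ell$ is lisse on $S^\circ$, and extends from there to a lisse sheaf $\mathcal H^i$ on $S$. The function*
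$$\tau(\lambda)=\sum_{i\ge I}(-1)^i\operatorname{Tr}(\mathrm{Frob},\mathcal H^i_\lambda)$$
*satisfies $|\tau-\bar R|\le4Bq^{I/2}$ on all of $S(\mathbb F_q)$, and $|R-\tau|\le Bq^{I/2}$ on $S^\circ(\mathbb F_q)$.*

*Proof.* Take $T\to S^\circ$ as in §3, and let $\Sigma\subset\bar V_0$ be the closed support of $R\Phi$. By Lemma 3, $\dim(\Sigma\cap\{w=0\})\le\sigma-1$. Since $\Sigma$ is projective, $\dim\Sigma\le\sigma$. By (5) and (6), specialization is an isomorphism in degrees $i\ge I$.

Every specialization is realized by such a $T$, so the sheaves are lisse on $S^\circ$. They extend to $S$ by Zariski–Nagata purity. Their total rank is at most $B$ by (1). Their irreducible constituents are pure on $S^\circ$, and hence on $S$ [De2, 1.8.10, 3.3.1, 3.4.1].

Let $\tau_m$ be the analogue of $\tau$ over $\mathbb F_{q^m}$. The group $H^i_c$ has weights at most $i$. So for odd $m$, we have $|R_m-\tau_m|\le Bq^{mI/2}$ on $S^\circ(\mathbb F_{q^m})$. Since $I\ge k-3n$, Lemma 1 shows that $\tau_m-\bar R_m$ has mean square $O_{f,g}(q^{mI})$ there.

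On $S\times S$, form the virtual sheaves
$$\mathcal G=\sum_{i\ge I}(-1)^i(p_1^*\mathcal H^i-p_2^*\mathcal H^i),\qquad\mathcal D=\mathcal G-\mathcal G\otimes(-1)^{\deg}.$$
The trace of $\mathcal D$ is $2(\tau_m(\lambda)-\tau_m(\lambda'))$ for odd $m$, and zero for even $m$. By Lemma 6, applied on $S^\circ\times S^\circ$, its surviving constituents have weight at most $I$. Their total rank is at most $4B$. Hence
$$|\tau(\lambda)-\tau(\lambda')|\le2Bq^{I/2}\qquad\text{for all }\lambda,\lambda'\in S(\mathbb F_q).$$
By Lemma 1 and (H), some $\lambda'\in S^\circ(\mathbb F_q)$ has
$$|R(\lambda')-\bar R|^2\le2^{2k+n+1}q^{k-3n}\le B^2q^I.$$
The triangle inequality completes the proof. ∎

**Proof of Theorem C.** By Proposition 4, (H) holds with $S^\circ=S$ and $\sigma=r+8$. Then $|R-\bar R|\le5Bq^{I/2}$, where $I=3r-n+13\le\frac32k-4n+13$. ∎

### The critical range

Put $\delta=\lfloor\varepsilon_0n\rfloor$, where $\varepsilon_0>0$ is a sufficiently small absolute constant. In particular we require $K\delta\le n/30$.

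**Proposition 8.** *Let $q$ and $n$ exceed a suitable absolute constant, and let $4n\le k\le4n+2\delta$. If $\lambda\in S(\mathbb F_q)$ has $\operatorname{ht}(\lambda)>K\delta$, then*
$$|R(\lambda)/\bar R-1|\le15\cdot4^{5n+6\delta}q^{3-\delta/2}.$$

*Proof.* Let $S^\circ$ be the open set where no nonzero $y$ of size at most $n/10$ satisfies $\operatorname{tr}(y\mu)\equiv0\ (g)$. Put $\sigma=r-\delta$.

*Step 1: (H) holds.* Suppose $0\ne\gamma\equiv c\lambda'\ (g)$ for a geometric point $\lambda'$. Choose $y\ne0$ of size $O(\operatorname{sz}\gamma+1)$ with $\operatorname{tr}(y\mathbf j\bar\gamma)=0$. The polynomial $\gcd(c,g)$ divides $\gamma$, and $\gcd(c,g)\,y$ satisfies the congruence for $\lambda'$. So for small $\varepsilon_0$, every point $\lambda'$ of $S^\circ$ has height greater than $K\delta$, and also $P_{\lambda'}=0$. Proposition 5 now gives the required dimension bound.

Over $\mathbb F_{q^m}$ there are at most $q^{m(n/5+2)}$ vectors $y$ of size at most $n/10$. Each imposes a primitive linear condition modulo a divisor of $g$ of degree at least $19n/20$. A hyperplane through the origin meets the quadric $N=f$ in a smooth surface, because $2f$ is a unit. So each $y$ excludes at most $2^nq^{m(2n+n/20)}$ points. In total, $S\setminus S^\circ$ has at most $2^nq^{m(9n/4+2)}$ points for every $m$. This proves (H).

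It now suffices to prove
$$|R(\lambda)-\tau(\lambda)|\le Bq^{I/2}\tag{14}$$
for our $\lambda$, which need not lie in $S^\circ$. Indeed, $I/2-(k-3n)\le3-\delta/2$, so Proposition 7 then gives the result.

*Step 2: two exceptional loci.* Work over $\kappa=\overline{\mathbb F}_q$. The space $P_\lambda$ has dimension at most two. It is defined over $F$, where $N$ is anisotropic. So it contains either no isotropic line, or exactly two, which Frobenius exchanges. Let $L_\pm\subset C$ be the subsets orthogonal to these two lines. If there are no such lines, put $L_\pm=\emptyset$.

The intersection $L_+\cap L_-$ lies in the two isotropic lines of $P_\lambda^\perp$. On each of them, the elements of $C$ are polynomial multiples of a single vector. That vector is not in $P_\lambda$, so its size exceeds $K_0\delta$. Hence
$$\dim(L_+\cap L_-)\le r-5\delta+1\le\sigma-3.\tag{15}$$

Since $S$ is smooth, there is an $\mathbb F_q[[z]]$-point of $S$ through $\lambda$ whose generic point lies in $S^\circ$. Let $\Sigma$ be the closed support of its vanishing cycles. It is stable under Frobenius.

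Let $Y$ be a component of $\Sigma$ with $\dim Y>\sigma$. By Lemma 3 and Proposition 5, each component of $Y\cap\{w=0\}$ lies in $\mathbb PL_+$ or in $\mathbb PL_-$. By Grothendieck's connectedness theorem [SGA2, XIII, §2], a hyperplane section of the irreducible projective variety $Y$ cannot be disconnected by removing a closed set of dimension less than $\dim Y-2$. In view of (15), the whole section lies in exactly one of $\mathbb PL_\pm$.

Let $\Sigma_\pm$ be the unions of the components $Y$ of the two types. Frobenius exchanges them. Intersecting with $w=0$ and using (15) shows that $\dim(\Sigma_+\cap\Sigma_-)\le\sigma$.

Let $\Sigma'$ be the union of $\Sigma_+\cap\Sigma_-$ and the remaining components of $\Sigma$. By (6),
$$H^i(\Sigma,R\Phi)=H^i_c(\Sigma\setminus\Sigma',R\Phi)\qquad(i\ge I).$$
The set $\Sigma\setminus\Sigma'$ is a disjoint union of two open sets exchanged by Frobenius. So any lift of Frobenius to the Galois group of $\mathbb F_q((z))$ has trace zero on each of these groups.

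*Step 3: traces.* For $i\ge I$, such a lift acts on $H^i_c(V_{\bar\eta})$ as Frobenius acts on $\mathcal H^i_\lambda$. Let $W$ be the image of $H^I_c(V_\lambda)$ in $H^I_c(V_{\bar\eta})$. Taking traces in (5) gives
$$\tau(\lambda)=(-1)^I\operatorname{Tr}(\mathrm{Frob},W)+\sum_{i>I}(-1)^i\operatorname{Tr}(\mathrm{Frob},H^i_c(V_\lambda)).$$
Thus $R(\lambda)-\tau(\lambda)$ is a signed sum of at most $B$ eigenvalues of weight at most $I$. This is (14). ∎

## 6. Residues of small height

We reduce these residues to a ternary problem, for which we need polynomial dependence on the modulus. The argument through toric periods follows Clozel and Ullmo [CU]; see [AT] for related results over function fields. A superscript $0$ denotes trace zero, and $v$ now denotes a place of $F$, with residue field of order $q_v$.

**Proposition 9.** *Let $q$ exceed a suitable absolute constant. Let $D,M\in A$ be nonzero, with $\deg D$ large in terms of $q$. Assume that $s\mid M$, $s^2\nmid D$, $\deg M\le\frac1{52}\deg D$, and $-D$ is not a square in $F_\infty$. For each $v\mid M$, let $Y_v\in\mathfrak O_v^0$ have norm $D$. Then some $Y\in\mathfrak O^0$ has norm $D$ and satisfies $Y\equiv Y_v\pmod{M\mathfrak O_v}$ for all $v\mid M$.*

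*Proof.* The field $E=F(\sqrt{-D})$ is nonsplit at $s$ and $\infty$. So there is $Y_*\in\mathbb B^0$ of norm $D$.

At finite $v\nmid M$, choose a primitive $Y_v\in\mathfrak O_v^0$ of norm $D$, equal to $Y_*$ for almost all $v$. At $v\mid M$ with $v\ne s$, we may assume that the content of $Y_v$ divides $M$. Otherwise replace it by $M\left(\begin{smallmatrix}0&-D/M^2\\1&0\end{smallmatrix}\right)$.

Let $G=\mathbb B^\times/F^\times$, and let $T$ be the centralizer of $Y_*$. Choose $b\in G(\mathbb A)$ with $b_v^{-1}Y_*b_v=Y_v$ at all finite $v$. Let $\mathsf U$ be the product of $G(F_\infty)$ and the principal congruence subgroup of level $M$. It suffices to show that $T(\mathbb A)b$ meets $G(F)\mathsf U$: if it meets $\beta\mathsf U$, take $Y=\beta^{-1}Y_*\beta$.

By class number one, $G(F)\backslash G(\mathbb A)/\mathsf U$ consists of $H\le|M|^4$ points of equal mass. Use probability measures, and put
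$$\mathcal P(\varphi)=\int_{T(F)\backslash T(\mathbb A)}\varphi(xb)\,dx.$$
Expand the indicator of the identity class in an orthonormal basis of pure tensors $\varphi$ in automorphic representations. Since $\sum|\varphi(1)|^2=H$, its period is positive provided that
$$|\mathcal P(\varphi)|<1/H\qquad\text{for every nonconstant basis vector }\varphi.\tag{16}$$

A one-dimensional representation is $\chi\circ N$ with $\chi_\infty=1$. Its period vanishes unless $\chi$ is trivial or is the character $\eta$ of $E/F$. The second case is excluded because $\eta_\infty\ne1$.

Now let $\varphi=\otimes\varphi_v$ lie in an infinite-dimensional representation $\Pi$, with unit vectors $\varphi_v$. We use Waldspurger's formula over function fields [CW, Qi]. Give the image of $\mathcal O_{E_v}^\times$ in $T(F_v)$ volume one, and let $\mathfrak d$ be the discriminant of $E/F$. In this normalization the formula gives
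$$|\mathcal P(\varphi)|^2\ll_q|\mathfrak d|^{-1/2}\left|\frac{L(\frac12,\Pi_E)}{L(1,\eta)^2L(1,\Pi,\mathrm{ad})}\prod_v\alpha_v\right|,$$
where
$$\alpha_v=\frac{L(1,\eta_v)L(1,\Pi_v,\mathrm{ad})}{\zeta_v(2)L(\frac12,\Pi_{E,v})}\int_{T(F_v)}\bigl(\Pi_v(b_v^{-1}xb_v)\varphi_v,\varphi_v\bigr)\,dx.$$
Here $\alpha_v=1$ for $v\nmid DM\infty$. By [Dr1] the local components are tempered, so the factor before each integral is $O(1)$.

All conductors have degree $O(\deg D)$. By [Dr1, De2], the global $L$-functions are rational functions whose numerators have degree $O(\deg D)$ and inverse roots of modulus $q^{1/2}$. The one attached to $\Pi_E$ is a polynomial. The other two have denominators of bounded degree, with inverse roots of modulus at most $q$. So the global quotient is at most $2^{O(\deg D)}$.

The integrals at $s$ and $\infty$ have modulus at most $2$. At any other place, [CHH] bounds the integrand by
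$$q_v^{4v(M)}(1+l)\,q_v^{-l/2}.$$
Here $l$ is the distance in the Bruhat–Tits tree between the vertex $o$ belonging to $b_v\mathfrak O_vb_v^{-1}$ and $xo$.

Let $c=c_v$ be the conductor exponent of the order $E_v\cap b_v\mathfrak O_vb_v^{-1}$. The vertices of conductor zero form a vertex, an edge or a line. Let $o_0,\dots,o_c=o$ be the geodesic from this set to $o$.

- The stabilizer of $o_i$ has volume at most $2q_v^{-i}$. If $o_i$ is the last of these vertices fixed by $x$, then $l=2(c-i)$.
- The elements moving $o_0$ by a distance $j\ge1$ have volume at most $2$, and for them $l=2c+j$.

Summing, the integral is $O\bigl(q_v^{4v(M)}(1+c_v)^2q_v^{-c_v}\bigr)$.

Our normalization of contents gives $v(D)\ge v(\mathfrak d)+2c_v\ge v(D)-2v(M)$ for $v\ne s,\infty$. Also $s^2\nmid D$. Multiplying the estimates, we obtain
$$H^2|\mathcal P(\varphi)|^2\ll_q2^{O(\deg D)}|M|^{13}|D|^{-1/2}\le2^{O(\deg D)}|D|^{-1/4}.$$
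The constant in the exponent is absolute. So (16) holds when $q$ is large and $\deg D$ is large in terms of $q$. ∎

**Proposition 10.** *Let $q$ exceed a suitable absolute constant, and let $n$ be large in terms of $q$. If $k\ge4n+3$ and $\lambda\in S(\mathbb F_q)$ has $\operatorname{ht}(\lambda)\le n/30$, then $R(\lambda)>0$.*

*Proof.* Take a nonzero element of $A\lambda+g\mathfrak O$ of least size. Write it as $\phi\gamma$, with $\phi\in A$ and $\gamma\in\mathfrak O$ primitive. Put
$$g_0=\gcd(\phi,g),\qquad g_1=g/g_0,\qquad m=N(\gamma),\qquad M=g_0ms.$$
Then $\gamma$ is a multiple of $\lambda$ modulo $g_1$, and $\deg M\le n/30+1$.

We claim that there is a residue class modulo $g^2s^2$ such that every $a$ in it has two properties. First, $s^2\nmid fm-a^2$. Second, at every finite $v$ there is $x_v\in\mathfrak O_v$ with
$$N(x_v)=f,\qquad x_v\equiv\lambda\ (g),\qquad x_v\equiv1\ (\mathbf j),\qquad\operatorname{tr}(x_v\bar\gamma)=2a.$$

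*Places $v\nmid gs$.* Multiplying on both sides by $\mathrm{SL}_2(A_v)$ reduces to $\bar\gamma=\operatorname{diag}(1,m)$. Then $x_v=\left(\begin{smallmatrix}2a&-f\\1&0\end{smallmatrix}\right)$ works for every $a$.

*Places $v\mid g$.* Lift $\lambda$ to $x_*$ of norm $f$. The matrix $z=\bar\gamma x_*$ is primitive. Try
$$x_v=x_*\begin{pmatrix}1+g^2XX'&gX\\gX'&1\end{pmatrix},\qquad X,X'\in A_v.$$
Then
$$\operatorname{tr}(x_v\bar\gamma)=\operatorname{tr}z+g^2XX'z_{11}+gXz_{21}+gX'z_{12}.$$
This takes every value in $\operatorname{tr}z+g^2A_v$. If $z_{21}$ or $z_{12}$ divides $g$, use only the corresponding variable. Otherwise a diagonal entry is a unit, by symmetry $z_{11}$, and we take $X'=1$.

*The place $s$.* Write $\bar\gamma=a_0+Y_0$ with $Y_0$ traceless, and require $a\equiv a_0\ (s)$. We need $z\in(1+\mathbf j\mathfrak O_s)\bar\gamma$ of trace $2a$ and norm $fm$. Since $\gamma$ is primitive, $\operatorname{ord}_sm\le1$.

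If $\operatorname{ord}_sN(Y_0)=\operatorname{ord}_sm$, then $(fm-a^2)/N(Y_0)\equiv1\ (s)$. Write this ratio as $\epsilon^2$ with $\epsilon\equiv1\ (s)$, and take $z=a+\epsilon Y_0$.

Otherwise $a_0$ is a unit and $Y_0\in\mathbf j\mathfrak O_s$. Choose $a$ modulo $s^2$ so that $\operatorname{ord}_s(fm-a^2)=1$. Take $z=a+\alpha\mathbf j$, where $\alpha\in A_s[\mathbf i]$ has norm $(a^2-fm)/s$. This proves the claim.

Choose $a$ in this class with $\deg a\le2n+1$. If $\deg(fm)$ is odd, then $a^2-fm$ has that same odd degree, because $k\ge4n+3$. If $\deg(fm)=2L$, then $L\ge2n+2$. In that case add a constant multiple of $t^{L-2n-2}g^2s^2$ to $a$, so that the coefficient of $t^{2L}$ in $a^2-fm$ is a nonsquare. In both cases $a^2-fm$ has degree $\deg(fm)$ and is not a square in $F_\infty$.

Each $x_v\bar\gamma$ is scalar modulo $g_1$. So $x_v\bar\gamma=a+g_1Y_v$, where $Y_v\in\mathfrak O_v^0$ has norm
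$$D=(fm-a^2)/g_1^2.$$
Thus $D\in A$ and $\deg D\ge2n$. Proposition 9 gives $Y\in\mathfrak O^0$ of norm $D$ with $Y\equiv Y_v\pmod{M\mathfrak O_v}$ at all finite $v$.

Put $x=(a+g_1Y)\gamma/m$. Then $N(x)=f$, and $x-x_v\in gs\,\mathfrak O_v$ at every finite $v$. So $x\in\mathfrak O$, and it is counted by $R(\lambda)$. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem B.** Let $k\ge4n+3$. If $k\ge4n+2\delta$, Theorem C gives
$$|R(\lambda)/\bar R-1|\le15q^7\,4^{5n}\bigl(64\,q^{-1/4}\bigr)^{k-4n}.$$
Since $\delta=\lfloor\varepsilon_0n\rfloor$ with $\varepsilon_0$ absolute, this is less than $1$ for $q\ge q_0$ and $n\ge n_0(q)$.

If $k<4n+2\delta$ and $\operatorname{ht}(\lambda)>K\delta$, the bound in Proposition 8 is less than $1$ for the same reason. In the remaining case $\operatorname{ht}(\lambda)\le n/30$, and Proposition 10 applies. So $R(\lambda)>0$ in every case. ∎

**Proof of Theorem A.** Every $x\equiv1\ (\mathbf j)$ of norm $t^k$ is a product of $k$ generators. Indeed, for $k\ge1$ the ideal $x\mathfrak O$ lies in a right ideal of norm $(t)$. That ideal is generated by one of the elements $1+\alpha\mathbf j$, and we use induction.

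*Upper bound.* Let a vertex be represented by a word $x_0$ of length $k_0$. Choose $k\in\{4n+3,4n+4\}$ with $k\equiv k_0\pmod2$. Apply Theorem B with $f=t^k$ and $\lambda=t^{(k-k_0)/2}x_0\bmod g$. This gives a word of length $k$ representing the same vertex.

*Lower bound.* We adapt the argument of [SZ1, §2]. Let $g$ be a prime power. By Theorem B the vertex set contains the image of $\mathrm{SL}_2(A/g)$. In particular $\log_q|X^{q,g}|=3n+O(1)$.

Choose $\gamma_1,\gamma_2\in\mathbb F_q[\mathbf i]$ of norm one such that $(\operatorname{tr}\gamma_1)^2$, $(\operatorname{tr}\gamma_2)^2$ and $4$ are distinct. Suppose both vertices $\gamma_i$ are represented by words $x_i$ of lengths $k_i<4n$. Then $x_i\bar\gamma_i=a_i+gY_i$ with $Y_i\in\mathfrak O^0$. Hence
$$a_i^2\equiv t^{k_i}\pmod{g^2},\qquad\deg a_i\le k_i/2<2n,\qquad2a_i(1)=\operatorname{tr}\gamma_i.$$
The only square roots of $1$ modulo $g^2$ are $\pm1$. If some $k_i$ is even, the degree bound therefore gives $a_i=\pm t^{k_i/2}$. If both are odd, say with $k_1\ge k_2$, it gives $a_1=\pm t^{(k_1-k_2)/2}a_2$. In either case, setting $t=1$ contradicts the choice of the $\gamma_i$. So the diameter is at least $4n$. ∎
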